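\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Uniform local limit theorems on nilpotent Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

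\begin{document}

\begin{abstract}
We prove the local limit theorem for centered random walk on any simply
connected nilpotent Lie group, uniformly over all left and right translations,
assuming only a second moment and a non-degenerate covariance. The measure may
be lattice, non-lattice or of mixed type. The same holds with arbitrary drift
if the group is stratified or of step at most three, or if the walk is
discrete. With drift in step four the statement is false: uniformity can fail
for a measure of compact support, and no fixed number of moments suffices in
all dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected nilpotent Lie group of step $s$, identified with
its Lie algebra $\fg$ by the exponential map, and let
$\fg=\fg^{[1]}\supset\fg^{[2]}\supset\cdots$ be the lower central series. Let
$S_N=X_1\cdots X_N$ be a product of independent elements of law $\mu$. Suppose
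that the projection $\mu_{\ab}$ of $\mu$ to $\fg/[\fg,\fg]$ has a mean
$\overline X$. Fix a complement $\fm^{(1)}$ of $[\fg,\fg]$, and let
$X\in\fm^{(1)}$ lift $\overline X$. The walk is \emph{centered} if $X=0$.

The scale of $S_N$ is governed by the \emph{weight filtration} of B\'enard and
Breuillard \cite{BB1},
\[
 \fg^{(0)}=\fg^{(1)}=\fg,\qquad
 \fg^{(w+1)}=[\fg,\fg^{(w)}]+[X,\fg^{(w-1)}].
\]
Write $\fg^{(w)}=\fm^{(w)}\oplus\fg^{(w+1)}$, let $x^{(w)}$ be the component of
$x$ in $\fm^{(w)}$, and set
\[
 D_rx=\sum_{w\ge1}r^wx^{(w)},\qquad |x|=\max_w\|x^{(w)}\|^{1/w},\qquad
 d=\sum_{w\ge1}\dim\fg^{(w)}.
\]
We say that $\mu$ has a moment of order $p$ if $\E|X_1|^p<\infty$. Two
conditions are in force throughout.
\begin{enumerate}
\item[i.] \emph{Second moment.} $\E|X_1|^2<\infty$.
\item[ii.] \emph{Full dimension.} No affine hyperplane supports $\mu_{\ab}$.
\end{enumerate}
Under these conditions the central limit theorem \cite{BB1} states that
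\begin{equation}\label{clt}
 D_{1/\sqrt N}\bigl(S_N\cdot(-NX)\bigr)\longrightarrow W\quad\text{in law},
\end{equation}
where $W$ has a density $v$ of Schwartz class. Put
$v_N(x)=N^{-d/2}v\bigl(D_{1/\sqrt N}(x\cdot(-NX))\bigr)$.

Let $\Omega$ be the closed subgroup of $G\times\zed$ generated by
$\supp\mu\times\{1\}$. Let $\Lambda_N=\{x:(x,N)\in\Omega\}$ and $L=\Lambda_0$.
Thus $S_N\in\Lambda_N=La^N$ for any $a\in\supp\mu$. The closed subgroup $L$ is
cocompact, and equals $G$ if $\mu_{\ab}$ is non-lattice, that is, not supported
on a coset of a proper closed subgroup (Lemma \ref{structure}). Let $m$ be the
Haar measure of $L$ for which $G/L$ has volume $1$, and $m_N$ its translate to
$\Lambda_N$. For $f\in C_c(G)$ and $g,h\in G$, the error in the local limit
theorem is
\[
 \Delta_N(f;g,h)=\E f(gS_Nh)-\int_{\Lambda_N}f(gxh)\,v_N(x)\,dm_N(x).
\]
Finally, let $d_0$ be the number $d$ computed in the graded Lie algebra
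$\bigoplus_i\fg^{[i]}/\fg^{[i+1]}$, with the same mean $\overline X$. One always
has $d_0\le d$.

\begin{theorem}\label{main}
Assume that $d=d_0$ or that $L$ is discrete. Then for every $f\in C_c(G)$, as
$N\to\infty$,
\begin{equation}\label{llt}
 \sup_{g,h\in G}|\Delta_N(f;g,h)|=o\bigl(N^{-d/2}\bigr).
\end{equation}
The equality $d=d_0$ holds for every centered walk, for every walk on a
stratified group, and for every walk on a group of step at most $3$.
\end{theorem}

\begin{rem}
The Heisenberg groups and the full unipotent matrix groups are stratified.
Diaconis and Hough \cite[Theorem 1]{DH} obtain \eqref{llt} on the
three-dimensional Heisenberg group, for centered $\mu$ of compact support. The
order of the moment in Theorem \ref{main} cannot be lowered, since on $\bR$ the
conclusion forces a finite variance.
\end{rem}

\begin{rem}
For discrete $L$ the theorem says that
$\Prob(S_N=x)=\vol(G/L)\,v_N(x)+o(N^{-d/2})$ uniformly in $x\in\Lambda_N$. This
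covers walks with drift on all finitely generated torsion-free nilpotent groups.
\end{rem}

In the remaining cases the difference $d-d_0$ controls what is lost. Let
\[
 \sE_N=\{x+tX:\ |x|\le R,\ |t|\le R^2\},\qquad R=N^{\frac12+\frac1{4s}}.
\]

\begin{theorem}\label{general}
Let $G$ and $\overline X$ be arbitrary. For each compact $K\subset G$,
\begin{equation}\label{upper}
 \sup_{g,h\in G}\Prob(gS_Nh\in K)\ll N^{-d_0/2}.
\end{equation}
If $\mu$ has a moment of order $2+d-d_0$, then
$\Delta_N(f;g,h)=o(N^{-d/2})$ for each $f\in C_c(G)$, uniformly over the pairs
$g,h$ of which at least one lies in $\sE_N$.
\end{theorem}

Neither the restriction on the translations nor the extra moments can be
dispensed with.

\begin{theorem}\label{counter}
For each $k\ge1$ there are a group $G_k$ of step $4$ and dimension $6k+2$, and a
mean $\overline X$ with $d=18k+2$ and $d_0=17k+2$, such that the following hold
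for a suitable compact set $K$.
\begin{enumerate}
\item[i.] There is a compactly supported $\mu$ of mean $\overline X$, with
$\mu_{\ab}$ non-lattice, such that along a sequence of $N$,
\[
 \sup_{g,h}\Prob(gS_Nh\in K)\ge N^{-d_0/2-o(1)}.
\]
In particular \eqref{llt} is false.
\item[ii.] If $p\ge2$ and $k>40(p+1)$, there is a $\mu$ of mean $\overline X$,
with $\mu_{\ab}$ non-lattice and with a moment of order $p$, such that
\[
 \limsup_{N\to\infty}N^{d/2}\,\Prob\bigl(S_N\cdot(-NX)\in K\bigr)=\infty.
\]
\end{enumerate}
\end{theorem}

\begin{rem}
On $G_k$ the exponent in \eqref{upper} is thus sharp, and the moment order $k+2$
of Theorem \ref{general} is correct up to a constant factor. We do not claim
that \eqref{llt} fails for some $\mu$ whenever $d>d_0$, and we obtain no rate of
convergence.
\end{rem}

The proof of Theorem \ref{main} does not use characteristic functions. We smooth
the law of $S_n$ at unit scale and sum it over $M\le n<2M$, obtaining a vector
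in $L^2(\Omega)$ which the walk moves very little. It is then almost fixed by
commutators of segments of the walk. These commutators lie \emph{exactly} in the
terms of the lower central series of $\Omega$, so they can be assembled into a
discrete approximation to Haar measure whose accuracy is unaffected by
conjugation. Averaging against this approximation gives first an upper bound,
and then enough smoothing to apply \eqref{clt}.

\section*{History}

The uniform local limit theorem on $\bR^n$ is due to Stone \cite{St}. On groups
of polynomial growth, Alexopoulos \cite{A1,A2} treats centered measures which
have a compactly supported density, or finite support in a discrete group.
Breuillard \cite{B} treats centered non-lattice measures of compact support on
the Heisenberg group. Diaconis and Hough \cite{DH} make that result uniform on
both sides without Cram\'er's condition, and obtain the optimal rate when the
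condition holds. Hough \cite{H} extends the second statement to all $G$, for
centered measures with many moments, and records the first as open in general.

The closest earlier result is that of B\'enard and Breuillard \cite{BB2}. They
allow drift and prove the conclusion of Theorem \ref{general} for non-lattice
$\mu_{\ab}$ and a moment of order greater than $d+2$, with one of $g,h$ in a
range like $\sE_N$. They leave open both the lattice case and uniformity in all
$g,h$. Theorems \ref{main} and \ref{general} treat the lattice case. Theorems
\ref{main} and \ref{counter} show that full uniformity holds for centered walks
and fails in general.

Several of our tools have antecedents. Adjoining a time coordinate of weight two
follows \cite{BB1}. The reduction to the abelianization through iterated
commutators underlies \cite{DH,H}, and large translations are handled in
\cite{H} through the small values of polynomials. The recursion in Proposition
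\ref{nash} is a form of Nash's argument, as adapted to groups in
\cite{HS,VSC}. Lifting to a free nilpotent group is a standard device, and
Lemma \ref{tails} uses the classical arguments of Ottaviani and
Hoffmann-J\o rgensen.

\section*{Notation and conventions}

The group law is written multiplicatively, so $x^{-1}=-x$ and the identity is
$0$. We write $G^{[i]}=\exp\fg^{[i]}$, $\fa_i=\fg^{[i]}/\fg^{[i+1]}$, and
$\pi_i:G^{[i]}\to\fa_i$ for the quotient homomorphism. An iterated group
commutator satisfies
\begin{equation}\label{comm}
 \pi_i([x_1,\dots,x_i])=[\pi_1x_1,\dots,\pi_1x_i],
\end{equation}
where on the right is the corresponding graded Lie bracket.

We use the following properties of the weight filtration \cite{BB1}. For
$w\ge2$, $\fg^{(w)}$ is spanned by the brackets of length $i\ge2$ having $l$
entries equal to $X$, with $i+l\ge w$. Also
$[\fg^{(w)},\fg^{(w')}]\subset\fg^{(w+w')}$ and $\fg^{(2s)}=0$.

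Fix a continuous $b\ge0$ on $G$ of integral $1$, supported in $\{|x|\le1\}$, and
put $b_r=r^{-d}\,b\circ D_{1/r}$. Nilpotent groups are unimodular, which is used
without comment. Implied constants may depend on $G$, $\mu$ and the test
functions. They never depend on $N$, on the translations, or on the length
function $\ell$ introduced below.

\section{Background to Theorems \ref{main} and \ref{general}}

\subsection{Space-time}
Call the last coordinate of $G\times\bR$ \emph{time}, and identify $G$ with the
slice of time $0$. Extend $D_r$ and $|\cdot|$ by giving $\chi=(X,1)$ weight $2$.
Since $[\chi,\fg^{(w)}]\subset\fg^{(w+2)}$, the Baker--Campbell--Hausdorff
formula shows that
\[
 x\circ_ry=D_{1/r}(D_rx\cdot D_ry)
\]
is a polynomial in $x$, $y$ and $1/r$. Its limit as $r\to\infty$ is a nilpotent
group law $\circ$. All these laws add times, have inverse $-x$, and preserve
Lebesgue measure on slices. Taking $r=|x|+|y|+1$ gives a constant $K_0\ge1$ with
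\begin{equation}\label{quasi}
 |xy|\le K_0(|x|+|y|+1).
\end{equation}

Put $Z_n=(S_n,n)=(S_n\cdot(-nX))\cdot n\chi\in\Omega$. By \eqref{clt}, if
$n/N\to t>0$ then
\begin{equation}\label{clt2}
 D_{1/\sqrt N}Z_n\longrightarrow W_t:=D_{\sqrt t}(W\circ\chi).
\end{equation}
On the slice of time $t$, $W_t$ has the density $V_t$ given by
$V_t(D_{\sqrt t}(u\circ\chi))=t^{-d/2}v(u)$. Primes will denote independent
copies.

\begin{lemma}\label{smooth}
Let $q(x)=\E\,b_{\delta\sqrt N}\bigl(Z_n^{-1}\,(x,N)\,(Z'_{N-n})^{-1}\bigr)$.
Then
\[
 \lim_{\delta\to0}\ \limsup_{N\to\infty}\ \sup_{N/5\le n\le N/2}\
 \sup_{x\in G}N^{d/2}|q(x)-v_N(x)|=0.
\]
\end{lemma}

\begin{proof}
Let $r=\sqrt N$, $u=D_{1/r}(x\cdot(-NX))$, $\zeta=D_{1/r}Z_n$ and
$\zeta'=D_{1/r}Z'_{N-n}$. Then $N^{d/2}v_N(x)=v(u)$ and
\[
 N^{d/2}q(x)=\E\,b_\delta(\zeta^{-1}\circ_ru\circ_r\chi\circ_r\zeta'^{-1}).
\]
Fix $\delta$ and pass to a sequence along which $n/N\to t$, and $u$ either tends
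to infinity or converges to some $u_0$. In the first case both quantities tend
to $0$, by tightness. In the second, \eqref{clt2} shows that $N^{d/2}q(x)$ tends
to
\[
 \int_Gb_\delta(y)\,\E\,V_{1-t}(y^{-1}\circ W_t^{-1}\circ u_0\circ\chi)\,dy.
\]
As $v$ is continuous and vanishes at infinity, this tends as $\delta\to0$ to
$\E\,V_{1-t}(W_t^{-1}\circ u_0\circ\chi)$, uniformly in $u_0$ and in
$t\in[\frac15,\frac12]$. By \eqref{clt2}, $W_t\circ W'_{1-t}$ has the law of
$W_1$. Comparing continuous densities, the last expression is
$V_1(u_0\circ\chi)=v(u_0)$.
\end{proof}

\subsection{The lower central series of $\Omega$}
Define closed normal subgroups of $\Omega$ by
\[
 L_1=L,\qquad L_2=\overline{[\Omega,\Omega]},\qquad
 L_{i+1}=\overline{[\Omega,L_i]}\quad(i\ge2).
\]
Then $L_i\subset G^{[i]}$, $L_{s+1}$ is trivial, and $A_i=L_i/L_{i+1}$ is
central in $\Omega/L_{i+1}$. Write $\overline y$ for the class in $A_i$ of
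$y\in L_i$. Normalize Haar measures on the $A_i$ so that successive integration
over $A_s,\dots,A_1$ gives $m$.

\begin{lemma}\label{structure}
Each $L_i$ is cocompact in $G^{[i]}$. The homomorphism $\pi_i:A_i\to\fa_i$ is
proper and has cocompact image. If $\mu_{\ab}$ is non-lattice then $L=G$.
Moreover
\begin{equation}\label{riemann}
 m\{|y|\le r\}\ll r^d\quad(r\ge1),\qquad
 \lim_{r\to\infty}\int_Lb_r\,dm=1.
\end{equation}
\end{lemma}

\begin{proof}
By full dimension $\pi_1(L)$ spans $\fa_1$, so by \eqref{comm} the subgroup
$\pi_i(L_i)$ spans $\fa_i$ and is cocompact there. Descending induction shows
that $L_i$ is cocompact in $G^{[i]}$. If $\pi_i(y)$ is bounded, cocompactness of
$L_{i+1}$ gives a bounded representative of $yL_{i+1}$, so $\pi_i$ is proper. In
the non-lattice case $\pi_1(L)$ is therefore both closed and dense. A subgroup
of a nilpotent group which maps onto the abelianization is the whole group, so
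$L=G$.

Choose $\psi\ge0$ in $C_c(G)$ with $\int_L\psi(cy)\,dm(y)=1$ for all $c$. Then
$\int_G\psi=1$, and $\int_GF=\int_G\psi(c)\int_LF(cy)\,dm(y)\,dc$ for integrable
$F$. Taking for $F$ the indicator of $\{|x|\le Cr\}$ gives the first part of
\eqref{riemann}. For the second take $F=b_r$. For $c\in\supp\psi$ the difference
$b_r(cy)-b_r(y)$ is uniformly $o(r^{-d})$, and it vanishes unless $|y|\ll r$.
\end{proof}

It is convenient to move the translations into $\Omega$. Given $g,h\in G$, write
$g=cg'$ and $a^Nh=h'c'$, with $g',h'\in L$ and $c,c'$ in a fixed compact set.
For $x\in\Lambda_N$,
\begin{equation}\label{reduce}
 f(gxh)=f^\sharp\bigl(g'\,(x,N)\,(a^{-N}h',-N)\bigr),\qquad
 f^\sharp=f(c\,\cdot\,c')|_L.
\end{equation}
The functions $f^\sharp$ are uniformly bounded and equicontinuous, with supports
in a common compact set. In particular $\int|f(gxh)|\,dm_N(x)\ll1$, so the
integral in $\Delta_N$ is always $O(N^{-d/2})$.

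\subsection{The two dimensions}
The weight filtration of the graded algebra has the form
$\bigoplus_i\fa_i^{(w)}$, and $d_0=\sum_id_i$ with
$d_i=\sum_{w\ge1}\dim\fa_i^{(w)}$. Choose complements in the filtration
$(\fa_i^{(w)})_w$ and put $|z|_i=\max_w\|z^{(w)}\|^{1/w}$ for $z\in\fa_i$. This
gauge is subadditive, and its ball of radius $r$ has volume $\asymp r^{d_i}$.

\begin{lemma}\label{dims}
One has $d_0\le d$, with equality in the three cases listed in Theorem
\ref{main}. If $d=d_0$, then $|\pi_i(y)|_i\ll|y|+1$ for all $y\in G^{[i]}$.
\end{lemma}

\begin{proof}
Let $\fb_i^{(w)}=\pi_i(\fg^{[i]}\cap\fg^{(w)})$. Then
$\fa_i^{(w)}\subset\fb_i^{(w)}$ and $\sum_i\dim\fb_i^{(w)}=\dim\fg^{(w)}$. Hence
$d_0\le d$, with equality exactly when $\fa_i^{(w)}=\fb_i^{(w)}$ for all $i,w$.

Equality is clear if $X=0$, or if $\fg$ is stratified and so isomorphic to its
graded algebra. For $i\le2$ one always has $\fa_i^{(w)}=\fb_i^{(w)}$, by the
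description of $\fg^{(w)}$ through brackets. If $s=i=3$, both spaces are $\fa_3$
when $w\le3$, while for $w\ge4$ the space $\fg^{(w)}$ is spanned by brackets of
length $3$.

Finally, the class of $\pi_i(y)$ modulo $\fb_i^{(w+1)}$ is a linear function of
the class of $y$ modulo $\fg^{(w+1)}$, so it has norm $O((|y|+1)^w)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Length functions}
Call a continuous function $\ell:\Omega\to[0,\infty)$ \emph{admissible} if
\[
 \ell(0)=0,\quad \ell(x^{-1})=\ell(x),\quad \ell(xy)\le\ell(x)+\ell(y),\quad
 \E\,\ell(Z_n)\le\sqrt n\ \ (n\ge1).
\]
The last condition is used only through the following consequence:
\begin{equation}\label{select}
 \text{if }\Prob(Z_n\in\mathscr V)\ge c>0,\text{ then some }
 z\in\mathscr V\cap\Omega\text{ has }\ell(z)\le\sqrt n/c.
\end{equation}

\begin{lemma}\label{words}
For each non-empty open $\mathscr V\subset L_i$ there is a constant
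$C_{\mathscr V}$ such that, for every admissible $\ell$, some $y\in\mathscr V$
has $\ell(y)\le C_{\mathscr V}$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the abstract group generated by $\supp\mu\times\{1\}$. Since $L$
is open in $\Omega$, $\Gamma\cap L$ is dense in $L$. For $i\ge2$, the $i$th term
of the lower central series of $\Gamma$ is dense in $L_i$. So there are a word
$\Phi$ and points $z_1,\dots,z_k\in\supp\mu\times\{1\}$ with
$\Phi(z_1,\dots,z_k)\in\mathscr V$, where $\Phi$ has exponent sum zero if $i=1$
and lies in the $i$th lower central term of the free group if $i\ge2$. Such a
word takes values in $L_i$ at \emph{all} tuples of elements of $\Omega$ of time
$1$. By continuity it maps a product of neighborhoods of the $z_j$ into
$\mathscr V$. Apply \eqref{select} with $n=1$ in each neighborhood.
\end{proof}

\begin{lemma}\label{net}
There is a constant $C$ with the following property. For each $i$ and each
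relatively compact neighborhood $\sO$ of the identity in $A_i$ there is a
constant $C_\sO$ such that, for every admissible $\ell$, there is a Borel map
$\sigma_i:A_i\to L_i$ with
\begin{equation}\label{netbound}
 \overline{\sigma_i(a)}\in a\sO,\qquad
 \ell(\sigma_i(a))+|\sigma_i(a)|\le C\,|\pi_i(\sigma_i(a))|_i+C_\sO .
\end{equation}
\end{lemma}

\begin{proof}
We first construct generators at scale $\rho=\sqrt n$, for $n$ large. Let
$e_1,\dots,e_q$ be an orthonormal basis of $\fa_1$, put $e_0=0$, and extend
$\pi_1$ to $\Omega$ by ignoring time. By the central limit theorem in $\fa_1$
and tightness in \eqref{clt2}, for a large constant $C'$ each of the events
\[
 \|\pi_1(Z_n)-n\overline X-\rho e_j\|\le\frac\rho{4q},\quad |Z_n|\le C'\rho
 \qquad(0\le j\le q)
\]
has probability $\gg1$. Use \eqref{select} to choose a point $z_j'$ in each. Put
$z_0=z_0'$, and $z_j=z_0^{-1}z_j'\in L$ for $j\ge1$. Then
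$\ell(z_j)+|z_j|\ll\rho$. Each $\rho e_j$ is a linear combination of
$\pi_1(z_1),\dots,\pi_1(z_q)$ with bounded coefficients. So is
$\rho^2\overline X-\pi_1(z_0)$.

For $i\ge2$ let $c_J\in L_i$ run over the commutators
$[z_{j_1},\dots,z_{j_i}]$, and for $i=1$ over $z_1,\dots,z_q$. Then
$\ell(c_J)+|c_J|\ll\rho$. For $i\ge2$, a bracket of $i$ vectors from
$\{\rho e_j,\rho^2\overline X\}$, of which $l$ are $\rho^2\overline X$, is
$\rho^{i+l}$ times a fixed vector of $\fa_i^{(i+l)}$. Those with $i+l\ge w$ span
$\fa_i^{(w)}$. Expanding \eqref{comm} multilinearly gives two facts, both
evident for $i=1$:
\begin{enumerate}
\item[(a)] $|\pi_i(c_J)|_i\ll\rho$;
\item[(b)] each $z\in\fa_i$ with $|z|_i\le\rho$ is a real combination of the
$\pi_i(c_J)$ with bounded coefficients.
\end{enumerate}

Let $\kappa>0$ be a small constant, let $r\ge r_0(\kappa)$, and suppose
$|z|_i\le r$. Take $n=\lceil(\kappa r)^2\rceil$. By (b),
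$z=\sum_Jt_J\pi_i(c_J)$ with $t_J=O_\kappa(1)$. The element
$y_0=\prod_Jc_J^{\lfloor t_J\rfloor}$ has $\ell(y_0)+|y_0|\ll_\kappa r$. By (a),
$|z-\pi_i(y_0)|_i\ll\kappa r$ with a constant independent of $\kappa$. Fix
$\kappa$ so that this is at most $r/(2K_0)$, and repeat with the remainder until
the scale falls below $r_0$. We obtain $y_0,y_1,\dots\in L_i$ with
$\ell(y_j)+|y_j|+1\ll(2K_0)^{-j}r$. By \eqref{quasi}, their product $y'$
satisfies
\[
 \ell(y')+|y'|\ll r,\qquad |z-\pi_i(y')|_i\le r_0 .
\]

Given $a\in A_i$, apply this with $z=\pi_i(a)$ and $r=\max(|z|_i,r_0)$. Since
$\pi_i$ is proper, $a\overline{y'}^{-1}$ lies in a fixed compact set. Let $\sO'$
be a symmetric neighborhood of the identity with $\sO'^2\subset\sO$. Cover the
compact set by the images of finitely many relatively compact open sets
$\mathscr V\subset L_i$ with
$\overline x\,\overline{x'}^{-1}\in\sO'$ for all $x,x'\in\mathscr V$. Lemma
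\ref{words} gives $y''\in L_i$ with $\ell(y'')+|y''|\ll_\sO1$ such that
$y=y'y''$ has $\overline y\in a\sO'$. As
$|\pi_i(a)|_i\le|\pi_i(y)|_i+O_\sO(1)$, the inequality in \eqref{netbound} holds
for $y$. Finally, partition $A_i$ into countably many Borel sets, each contained
in a translate $a\sO'$, and let $\sigma_i$ take the corresponding value $y$ on
that set.
\end{proof}

In the discrete case the weights of $G$ itself can be used.

\begin{lemma}\label{discrete}
If $L$ is discrete, then $\ell(y)\ll|y|+1$ for all $y\in L$ and all admissible
$\ell$.
\end{lemma}

\begin{proof}
Choose $\zeta$ and $\kappa>0$ such that $V_1(\zeta\circ u)>0$ for all $u\in G$
with $|u|\le\kappa$. Let $|y|\le r$, $n=\lceil(r/\kappa)^2\rceil$ and
$u=D_{1/\sqrt n}y$. Fix $\epsilon>0$. By \eqref{clt2} and compactness, for large
$r$ the point $D_{1/\sqrt n}Z_n$ lies within $\epsilon$ of $\zeta$ with
probability $\gg_\epsilon1$, and likewise within $\epsilon$ of $\zeta\circ u$.
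Choose corresponding points $z,z'$ by \eqref{select}. Then $y_0=z^{-1}z'\in L$
has $\ell(y_0)\ll_\epsilon r$. If $\epsilon$ is small and $r$ is large, then
$D_{1/\sqrt n}(y_0^{-1}y)$ is so close to $0$ that $|y_0^{-1}y|\le r/2$.
Iterating leaves finitely many elements, to which Lemma \ref{words} applies.
\end{proof}

\subsection{Approximation of Haar measure}
Let $\sO=(\sO_i)$ be relatively compact neighborhoods of the identity in the
$A_i$. Call a measure $\omega$ on $L$ \emph{$\sO$-regular} if it is the image of
Haar measure on $\prod_iA_i$ under a map
\[
 (a_1,\dots,a_s)\mapsto\sigma_1(a_1)\cdots\sigma_s(a_s),
\]
where the $\sigma_i:A_i\to L_i$ are Borel and
$\overline{\sigma_i(a)}\in a\sO_i$. In this subsection $g,h$ range over elements
of $\Omega$ with $gh\in L$.

\begin{lemma}\label{regular}
Let $f\in C_c(L)$. The supremum over $g,h$ and $\sO$-regular $\omega$ of
\[
 \Bigl|\int f(gyh)\,d\omega(y)-\int f\,dm\Bigr|
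\]
is finite, and tends to $0$ as the $\sO_i$ shrink to the identity.
\end{lemma}

\begin{proof}
We prove the same statement on $L/L_{i+1}$, using the first $i$ factors, by
induction on $i$. The case $i=0$ is trivial. For $F\in C_c(L/L_{i+1})$ put
$F'(x)=\int_{A_i}F(xa)\,da$, so that $F'\in C_c(L/L_i)$. Since $A_i$ is central
in $\Omega/L_{i+1}$, for $x\in L$ we have
\[
 \Bigl|\int_{A_i}F(gx\sigma_i(a)h)\,da-F'(gxh)\Bigr|
 \le\int_{A_i}\sup_{e\in\sO_i}|F(gxhae)-F(gxha)|\,da
 \le\epsilon\,F_1'(gxh).
\]
Here $F_1\ge0$ is a compactly supported continuous function equal to $1$ on
$(\supp F)\sO_i^{-1}$, which may be kept fixed as $\sO_i$ shrinks, and
$\epsilon\to0$ by uniform continuity. Apply the inductive hypothesis to $F'$ and
$F_1'$.
\end{proof}

\begin{proposition}\label{sample}
Assume that $d=d_0$ or that $L$ is discrete. Let $f\in C_c(L)$ and $\eta>0$. For
every admissible $\ell$ there is a Radon measure $\omega$ on $L$ such that
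\begin{gather}
 \Bigl|\int f(gyh)\,b_r(y)\,d(\omega-m)(y)\Bigr|\le\eta\,r^{-d}
 \quad\text{for all $g,h$ and all $r>0$},\label{samplea}\\
 \ell(y)\le C|y|+C_\eta\quad\text{for $\omega$-almost every $y$}.\label{sampleb}
\end{gather}
Here $C$ depends only on $\mu$, and $C_\eta$ only on $\mu,f,\eta$.
\end{proposition}

\begin{proof}
If $L$ is discrete, take $\omega=m$ and use Lemma \ref{discrete}. Now let
$d=d_0$.

We claim that \eqref{samplea} holds for all $\sO$-regular $\omega$ once $\sO$ is
small enough. If not, there are counterexamples $\omega_n,g_n,h_n,r_n$ with
$\sO$ shrinking to the identity. By Lemma \ref{regular}, the images $\omega_n'$
of $\omega_n$ under $y\mapsto g_nyh_n$ converge vaguely to $m$. It suffices to
show that, along a subsequence,
\begin{equation}\label{vague}
 \int f(x)\,b(P_n(x))\,d(\omega_n'-m)(x)\to0,\qquad
 P_n(x)=D_{1/r_n}(g_n^{-1}xh_n^{-1}).
\end{equation}
The support of $f$ meets finitely many components of $L$, so we may assume that
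it lies in one. This component is a translate of a connected subgroup of $G$.
Parametrize it by the Lie algebra of that subgroup. Then $m$ is a Lebesgue
measure, and $P_n$ is a polynomial map of degree at most $s$.

Pass to a subsequence. If the $P_n$ converge, then the integrands converge
uniformly and \eqref{vague} follows. Otherwise $\|P_n\|\to\infty$ and
$P_n/\|P_n\|\to P\ne0$. For large $n$ the integrand is then supported in any
given neighborhood of the compact $m$-null set $\{P=0\}\cap\supp f$. It is thus
dominated by a fixed function in $C_c(L)$ of arbitrarily small integral, and
\eqref{vague} follows again. This proves the claim.

Fix such an $\sO$, and form $\omega$ from the maps of Lemma \ref{net}. Let
$y=y_1\cdots y_s$ with $y_i=\sigma_i(a_i)$, and put $u_i=y_i\cdots y_s\in L_i$.
Since $\pi_i(y_i)=\pi_i(u_i)$, Lemma \ref{dims} and \eqref{netbound} give
\[
 \ell(y_i)+|y_i|\ll|u_i|+C_\sO+1.
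\]
Also $|u_{i+1}|\le K_0(|y_i|+|u_i|+1)$. As $u_1=y$, induction on $i$ proves
\eqref{sampleb}.
\end{proof}

For the upper bound a cruder statement suffices, and it holds in all cases. Put
$d_*=d$ if $L$ is discrete, and $d_*=d_0$ otherwise.

\begin{lemma}\label{crude}
For all $r$ larger than a constant and all admissible $\ell$, there is a
probability measure $\beta$ on $L$ such that $\ell\ll r$ almost everywhere and,
for each $f\in C_c(L)$,
\[
 \sup_{g,h}\int|f(gyh)|\,d\beta(y)\ll_fr^{-d_*}.
\]
\end{lemma}

\begin{proof}
If $L$ is discrete, normalize $m$ on $\{|y|\le r\}$, and use Lemma
\ref{discrete} and \eqref{riemann}. Otherwise fix $\sO$ and take the maps
$\sigma_i$ of Lemma \ref{net}. As $\pi_i(A_i)$ is closed and cocompact, the set
$\{a:|\pi_i(a)|_i\le r\}$ has finite measure $\gg r^{d_i}$. Let $\beta$ be the
image of normalized Haar measure on the product of these sets. Then
$\beta\ll r^{-d_0}\omega$ as an inequality of measures, with $\omega$ an
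$\sO$-regular measure. Apply \eqref{netbound} and Lemma \ref{regular}.
\end{proof}

\subsection{The upper bound}
Give $\Omega$ the Haar measure which restricts to $m$ on $L$, and let
$T_yF(x)=F(xy^{-1})$, a unitary operator on $L^2(\Omega)$. Write
$T_\beta=\int T_y\,d\beta(y)$. Let $\phi,\psi\in C_c(L)$ be non-negative and
non-zero, extended by zero to $\Omega$. For $g,h\in\Omega$ define
\[
 F_n(x)=\E\,\phi(xZ_n^{-1}g^{-1}),\qquad F_n^*(x)=\E\,\psi(xZ_nh).
\]

\begin{proposition}\label{nash}
Uniformly in $g$ and $h$, $\|F_n\|_2+\|F_n^*\|_2\ll n^{-d_*/4}$.
\end{proposition}

\begin{proof}
The $F_n$ are supported on distinct slices and satisfy
$F_{n+k}=\E\,T_{Z_k}F_n$. Hence they are orthogonal, and $\alpha_n=\|F_n\|_2^2$
is non-increasing. Put
\begin{equation}\label{Udef}
 U=\sum_{M\le n<2M}F_n,\qquad
 \ell(y)=\frac{\|T_yU-U\|_2}{\sqrt{2\alpha_M}}.
\end{equation}
This length function is admissible, because
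\[
 \E\|T_{Z_k}U-U\|_2^2
 =2\|U\|_2^2-2\Bigl\langle\sum_{M+k\le n<2M+k}F_n,\,U\Bigr\rangle
 \le2k\alpha_M.
\]
Take $\beta$ from Lemma \ref{crude}. Then
$\|U-T_\beta U\|_2\ll r\sqrt{\alpha_M}$. Moreover
$\|T_\beta F_n\|_1=\|\phi\|_1$, and with $\check\phi(x)=\phi(x^{-1})$,
\[
 T_\beta F_n(x)=\E\int\check\phi(gZ_nyx^{-1})\,d\beta(y)\ll r^{-d_*}.
\]
The $T_\beta F_n$ also lie on distinct slices, so
$\|T_\beta U\|_2^2\ll Mr^{-d_*}$. Since $\|U\|_2^2\ge M\alpha_{2M}$, the choice
$r=\delta\sqrt M$ gives, for $M\ge M_0(\delta)$,
\[
 \sqrt{\alpha_{2M}}\le C\delta^{-d_*/2}M^{-d_*/4}+C\delta\sqrt{\alpha_M}.
\]
Fix $\delta$ with $C\delta\le2^{-1-d_*/4}$. Induction along powers of $2$,
starting from $\alpha_n\le\|\phi\|_2^2$, gives $\alpha_n\ll n^{-d_*/2}$.

For $F^*$ we have $F^*_{n+k}=\E\,T_{Z_k^{-1}}F_n^*$. The same argument applies,
since $\ell(Z_k^{-1})=\ell(Z_k)$.
\end{proof}

Now let
\begin{equation}\label{fconv}
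 f(z)=\int_L\phi(x)\psi(xz)\,dm(x),
\end{equation}
and suppose that the times of $g$ and $h$ add to $-N$. A change of variable
gives, for $y\in L$ and $0\le n\le N$,
\begin{equation}\label{pair}
 \langle T_yF_n,F^*_{N-n}\rangle=\E f(gZ_n\,y\,Z'_{N-n}h).
\end{equation}
Taking $y$ to be the identity and $n=\lfloor N/2\rfloor$ shows that
$\E f(gZ_Nh)\ll N^{-d_*/2}$. The indicator of any compact subset of $L$ is
bounded by a function of the form \eqref{fconv}. So by \eqref{reduce}, for
compact $K\subset G$,
\begin{equation}\label{upper2}
 \sup_{g,h\in G}\Prob(gS_Nh\in K)\ll N^{-d_*/2}.
\end{equation}
This proves \eqref{upper}.

\subsection{Reduction to the central limit theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The last assertion is contained in Lemma \ref{dims}. Under the hypothesis of the
theorem $d_*=d$, so both terms of $\Delta_N$ are uniformly $O(N^{-d/2})$. The
functions $f^\sharp$ in \eqref{reduce} can be approximated uniformly, to any
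given accuracy, by finitely many linear combinations of functions \eqref{fconv},
with supports in a fixed compact set. It therefore suffices to show, for $f$ as
in \eqref{fconv}, that
\begin{equation}\label{goal}
 \E f(gZ_Nh)=\int_{\Lambda_N}f(g\,(x,N)\,h)\,v_N(x)\,dm_N(x)+o(N^{-d/2}),
\end{equation}
uniformly over $g,h\in\Omega$ whose times add to $-N$.

Fix $0<\delta<1$. Put $\eta=\delta^{d+1}$, $r=\delta\sqrt N$ and
$M=\lfloor N/4\rfloor$. Take $U$ and $\ell$ from \eqref{Udef}, take $\omega$
from Proposition \ref{sample}, and let $\beta=b_r\,\omega$. In what follows,
implied constants are independent of $\delta$, and $N$ is large in terms of
$\delta$.

To find the mass of $\beta$, integrate \eqref{samplea} over the left translation
in $L$, with trivial right translation. Only translations of size $O(r)$
contribute, and $\int f\,dm>0$. By \eqref{riemann}, $\beta(L)=1+O(\delta)$. By
\eqref{sampleb}, $\ell\ll r$ almost everywhere for $\beta$. Proposition
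\ref{nash} now gives
\[
 \|U-T_\beta U\|_2\le|1-\beta(L)|\,\|U\|_2+\sqrt{2\alpha_M}\int\ell\,d\beta
 \ll\delta N^{\frac12-\frac d4}.
\]
By orthogonality, some $n\in[M,2M)$ has
$\|F_n-T_\beta F_n\|_2\ll\delta N^{-d/4}$. Pair this with $F^*_{N-n}$, using
\eqref{pair} and Proposition \ref{nash}:
\[
 \E f(gZ_Nh)=\E\int f(gZ_n\,y\,Z'_{N-n}h)\,b_r(y)\,d\omega(y)
 +O(\delta N^{-d/2}).
\]
Apply \eqref{samplea} with the translations $gZ_n$ and $Z'_{N-n}h$. It replaces
$\omega$ by $m$ at a cost of $\eta r^{-d}=\delta N^{-d/2}$. The substitution
$(x,N)=Z_nyZ'_{N-n}$ then gives
\[
 \E f(gZ_Nh)=\int_{\Lambda_N}f(g\,(x,N)\,h)\,q(x)\,dm_N(x)+O(\delta N^{-d/2}),
\]
with $q$ as in Lemma \ref{smooth}. Since
$\int f(g\,(x,N)\,h)\,dm_N(x)=\int f\,dm$, that lemma proves \eqref{goal} on
letting $N\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Proof of Theorem \ref{general}}

The bound \eqref{upper} has been proved. For the asymptotic we lift the walk to
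a stratified group, and use the following tail estimate there.

\begin{lemma}\label{tails}
Fix $A,B>0$. For $n\le N$ and $\rho\ge1$,
\[
 \Prob\Bigl(|Z_n|\ge\rho\sqrt N,\ \max_{j\le n}|X_j|\le B\sqrt N\Bigr)
 \ll_{A,B}\rho^{-A}.
\]
\end{lemma}

\begin{proof}
By tightness choose $\rho_0$ with $\Prob(|Z_n|>\rho_0\sqrt N)\le\frac1{10}$ for
all $n\le N$, and let $\rho_1=K_0(2\rho_0+1)$. Put $\tau_0=0$, and let
$\tau_{l+1}$ be the first $n>\tau_l$ with
$|Z_{\tau_l}^{-1}Z_n|>\rho_1\sqrt N$. Given $\tau_1\le N$, with probability at
least $\frac9{10}$ we have $|Z_{\tau_1}^{-1}Z_N|\le\rho_0\sqrt N$, and then
$|Z_N|>\rho_0\sqrt N$ by \eqref{quasi}. Thus $\Prob(\tau_1\le N)\le\frac19$, and
$\Prob(\tau_l\le N)\le9^{-l}$ by the Markov property.

If $\tau_l>N$ and the steps obey the stated bound, then $Z_n$ is a product of at
most $2l$ elements of size $O_B(\sqrt N)$. Repeated bisection in \eqref{quasi}
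gives $|Z_n|\ll_Bl^{C}\sqrt N$. Take $l$ to be a small multiple of $\rho^{1/C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\tilde\fg$ be the free nilpotent Lie algebra of step $s$ on $\fm^{(1)}$,
with the weight filtration defined by $X$. Objects attached to it carry a tilde.
The natural map $\Pi:\tilde\fg\to\fg$ sends $\tilde\fg^{(w)}$ onto $\fg^{(w)}$,
and its kernel $\fk$ lies in $[\tilde\fg,\tilde\fg]$. Choose a linear section
$\iota$, equal to the identity on $\fm^{(1)}$, with
$\iota(\fm^{(w)})\subset\tilde\fg^{(w)}$. Let $\tilde\fm^{(w)}$ be the sum of
$\iota(\fm^{(w)})$ and a complement of $\fk\cap\tilde\fg^{(w+1)}$ in
$\fk\cap\tilde\fg^{(w)}$. Then $\Pi$ commutes with dilations, and the ball of
radius $r$ in $\fk$ has volume $\asymp r^{\tilde d-d}$.

Let $\tilde X_n$ be the sum of $\iota(X_n)$ and an independent uniform point of
the unit ball of $\fk$. The lifted walk satisfies conditions i and ii, and
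$\tilde\fg$ is stratified, so Theorem \ref{main} applies to it. The group
$\tilde\Omega$ contains $\fk$, so it is the full preimage of $\Omega$. With
compatible Haar measures, $v_N(\Pi x)=\int_\fk\tilde v_N(kx)\,dk$, since both
sides are continuous densities of the same law. Choose
$\tilde f\in C_c(\tilde G)$ with $\int_\fk\tilde f(kx)\,dk=f(\Pi x)$. For lifts
$\tilde g,\tilde h$ of $g,h$,
\begin{equation}\label{fiber}
 \Delta_N(f;g,h)=\int_\fk\tilde\Delta_N(\tilde f;k\tilde g,\tilde h)\,dk.
\end{equation}

We treat $h\in\sE_N$. The case $g\in\sE_N$ is symmetric, with $k$ placed on the
right. Take $\tilde h=\iota(h)$. Then $\ad\tilde h$ is a sum, over $l\ge1$, of
operators of norm $O(R^l)$ which raise the weight by at least $l$. For
$c\in\supp\tilde f$, the component of weight $w$ of
$\tilde hc\tilde h^{-1}=e^{\ad\tilde h}c$ is therefore $O(R^{w-1})$. Since
$w<2s$,
\begin{equation}\label{conj}
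 |\tilde hc\tilde h^{-1}|\ll R^{1-\frac1{2s}}\le\sqrt N.
\end{equation}

Put $x_k=\tilde g^{-1}k^{-1}\tilde h^{-1}$ and
$\sK(\rho)=\{k\in\fk:|(x_k,N)|\le\rho\sqrt N\}$ for $\rho\ge1$. If
$k,k'\in\sK(\rho)$, then $x_kx_{k'}^{-1}=\tilde g^{-1}k^{-1}k'\tilde g\in\fk$
has size $O(\rho\sqrt N)$. Conjugation preserves Haar measure on $\fk$, so
\begin{equation}\label{Kvol}
 \vol\sK(\rho)\ll(\rho\sqrt N)^{\tilde d-d}.
\end{equation}
For fixed $\rho$, Theorem \ref{main} shows that $\sK(\rho)$ contributes
$o(N^{-d/2})$ to \eqref{fiber}. Off $\sK(\rho)$ we bound the two terms of
$\tilde\Delta_N$ separately.

First remove the event that $|X_n|>\sqrt N$ for some $n\le N$. For each $n$,
condition on the half of the walk containing step $n$, and apply \eqref{upper}
to the other half. After integration over all of $\fk$, this event contributes
\[
 \ll N\,\Prob(|X_1|>\sqrt N)\,N^{-d_0/2}=o(N^{-d/2}),
\]
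by the moment of order $2+d-d_0$.

Now let $\rho$ be large and $k\notin\sK(\rho)$. If $\tilde f(k\tilde gx\tilde
h)\neq0$, then $x=x_k\cdot\tilde hc\tilde h^{-1}$ for some
$c\in\supp\tilde f$. By \eqref{conj}, both $|(x,N)|$ and $|x\cdot(-NX)|$ are
$\gg\rho\sqrt N$. As $\tilde v$ is Schwartz, the integral in $\tilde\Delta_N$ is
$O_A(\rho^{-A}N^{-\tilde d/2})$. In the expectation, one of the two halves of
$\tilde Z_N$ must have size $\gg\rho\sqrt N$, while all steps have size
$O(\sqrt N)$. Apply Lemma \ref{tails} to that half and \eqref{upper2}, on
$\tilde G$, to the other. This gives the same bound.

Sum over the shells $\sK(2^{j+1}\rho)\setminus\sK(2^j\rho)$, using \eqref{Kvol}
and $A=\tilde d-d+1$. The total is $O(\rho^{-1}N^{-d/2})$. Let $N\to\infty$ and
then $\rho\to\infty$.
\end{proof}

\section{Failure in step four, proof of Theorem \ref{counter}}

\subsection{The groups}
Let $\sR$ be the unital subalgebra of $\bR[z]/(z^7)$ generated by $y=z^2$ and
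$t=z^3$. It has basis $1,y,t,y^2,ty,y^3$, and
\[
 t^2=y^3,\qquad ty^2=t^2y=t^3=y^4=0.
\]
Let $G_k$ be the set of pairs $(x,u)$ with $x\in\bR t+\bR y$ and $u\in\sR^k$,
with product
\[
 (x,u)(x',u')=(x+x',\,u+e^xu').
\]
The bracket is $[x,u]=xu$, and the step is $4$. The abelianization records $x$
and the constant term of $u$. Take $X=(t,0)$. In each copy of $\sR$ the basis
elements have weights $1,2,3,3,4,5$. The last weight is $5$ because $y^3=t^2$
arises from $1$ by bracketing twice with $X$. In the graded algebra $t^2=0$, and
$y^3$ has weight $4$. Thus $d=18k+2$ and $d_0=17k+2$.

\subsection{The measures}
Let $N_1=4$ and $N_{j+1}=2^{N_j}$, and put
\[
 \epsilon_j=\sum_{i\ge j}N_i^{-5},\qquad\lambda=\epsilon_1,\qquad
 q_j=\lfloor\epsilon_j^{-2}\rfloor.
\]
Let $\xi,\xi'$ and the coordinates of $u\in\bR^k\subset\sR^k$ take each value
$\pm2^{-j}$, $j\ge1$, with probability $N_j^{-2}$, and otherwise the value $0$.
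Let $B$ be Bernoulli of mean $\lambda$. For part i set $J=0$. For part ii let
$J$ take each value $\pm q_j$ with probability $q_j^{-p-1}$, and otherwise the
value $0$. All these variables are independent. Let $\mu$ be the law of $(x,u)$,
where
\[
 x=\tau(t+\lambda y)+\sigma y,\qquad\tau=1+\xi,\qquad\sigma=\xi'+J-B.
\]
Then $\E x=t$ and $\E u=0$. Differences of points in the support of $\mu_{\ab}$
include $2^{-j}$ times each vector of a fixed basis, so $\mu_{\ab}$ is
non-lattice. The logarithm of $(x,u)$ is $(x,\frac{x}{e^x-1}u)$, which has size
$O(1+\|x\|)$ for $|\cdot|$. So $\mu$ has compact support in part i, and a moment
of order $p$ in part ii.

The following elementary bound is used twice.

\begin{lemma}\label{atom}
Let $Y$ be a finite sum of independent symmetric vectors in $Q^{-1}\zed^l$, each
equal to $0$ with probability at least $\frac12$. If the coordinates of $Y$ have
standard deviations $s_1,\dots,s_l$, then
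$\Prob(Y=0)\gg_l\prod_i(1+Qs_i)^{-1}$.
\end{lemma}

\begin{proof}
The characteristic function of $Y$ is non-negative, so $0$ is a most likely
value. By Chebyshev's inequality, half of the mass lies on
$O_l(\prod_i(1+Qs_i))$ points.
\end{proof}

\subsection{Concentration at time $N_j$}
Take $j$ large, and write $N=N_j$, $\epsilon=\epsilon_j\asymp N^{-5}$ and
$q=q_j\le N^{10}$.

\begin{proposition}\label{conc}
Let $g=(-qy,0)$. There is a fixed compact set $K$ such that
\[
 \Prob\bigl(gS_Ng^{-1}\cdot(-NX)\in K\bigr)\ge N^{-d_0/2-o(1)}.
\]
\end{proposition}

\begin{proof}
Put $t'=t+\epsilon y$. Each step has
\[
 x=\tau t'+\eta y,\qquad\eta=\sigma+(\lambda-\epsilon)\tau.
\]
With probability $1-O(1/N)$, none of the values $\pm2^{-i}$ or $\pm q_i$ with
$i\ge j$ is drawn in the first $N$ steps. Condition on this event. The variables
remain independent, and $\xi,\xi',J,u$ remain symmetric. Since
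$\lambda-\epsilon\in N_{j-1}^{-5}\zed$, the variables $\tau$, $\eta$ and the
coordinates of $u$ lie in $Q^{-1}\zed\cap[-Q,Q]$, where
$Q=N_{j-1}^{11}=N^{o(1)}$. Also $\E\eta=-\epsilon$. Let $T_n$ and $H_n$ be the
partial sums of the $\tau$ and of the $\eta$.

We first constrain the $x$-coordinates. By Lemma \ref{atom},
$\Prob(T_N=N)\ge N^{-1/2-o(1)}$. Let $Y=\sum_{n\le N}(\xi'_n+J_n)$. As $N$ is
even, $Y$ is the difference of two independent identically distributed variables
of variance $O(NQ^2)$. Some interval of length $\sqrt N$ contains each of them
with probability $\gg Q^{-1}$, so $\Prob(|Y|\le\sqrt N)\gg Q^{-2}$. Given such a
$Y$, the de Moivre--Laplace theorem shows that
$\sum_nB_n=\lfloor\lambda N+Y\rfloor$ with probability $\gg N^{-1/2}$. By
Hoeffding's inequality, $\max_n|H_n|\le Q\sqrt N\log N+1$ except with
probability $O(N^{-2})$. Altogether, with probability at least $N^{-1-o(1)}$,
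\begin{equation}\label{xevent}
 \sum_{n\le N}x_n\in Nt+[0,1)y,\qquad \max_n|T_n|\le2N,\qquad
 \max_n|H_n|\le N^{\frac12+o(1)}.
\end{equation}

Condition on $x_1,\dots,x_N$ satisfying \eqref{xevent}. The second component of
$S_N$ is
\[
 \mathbf u=\sum_{n\le N}e^{T_{n-1}t'+H_{n-1}y}u_n
 =\sum_{a+b\le3}M_{ab}\frac{t'^{\,a}y^b}{a!\,b!},\qquad
 M_{ab}=\sum_{n\le N}T_{n-1}^aH_{n-1}^b\,u_n.
\]
Each coordinate of $M_{ab}$ lies in $Q^{-4}\zed$, has variance at most
$N^{1+2a+b+o(1)}$, and has absolute value $O(N^4)$. Over the six pairs
\[
 (a,b)=(0,0),\ (0,1),\ (1,0),\ (0,2),\ (1,1),\ (0,3),
\]
the numbers $1+2a+b$ add to $17$. By Lemma \ref{atom}, these six vectors
$M_{ab}$ all vanish with probability at least $N^{-17k/2-o(1)}$.

When they vanish, $\mathbf u$ is a combination of
\[
 t'^2=y^3+2\epsilon ty+\epsilon^2y^2,\qquad t'y^2=\epsilon y^3,\qquad
 t'^2y=\epsilon^2y^3,\qquad t'^3=\epsilon^3y^3,
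\]
with coefficients $O(N^4)$. Multiplication by $e^{-qy}$ fixes the last three
vectors, while
\[
 e^{-qy}t'^2=(1-q\epsilon^2)y^3+2\epsilon ty+\epsilon^2y^2=O(\epsilon).
\]
Hence $e^{-qy}\mathbf u=O(N^4\epsilon)=O(1)$, and
\[
 gS_Ng^{-1}\cdot(-NX)=\Bigl(\sum_nx_n-Nt,\ e^{-qy}\mathbf u\Bigr)
\]
is bounded. The total probability is at least
$N^{-1-17k/2-o(1)}=N^{-d_0/2-o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Part i follows from Proposition \ref{conc}, because the integral in $\Delta_N$
is uniformly $O(N^{-d/2})$ and $d_0<d$.

For part ii, consider $N+2$ steps and put $c=(t+\lambda y,0)$. With probability
$\gg q^{-2(p+1)}\ge N^{-20(p+1)}$, the first step is $cg$ and the last is
$g^{-1}c$. Then $S_{N+2}=c\,gS_N'g^{-1}c$, with $S'_N$ an independent copy of
$S_N$. As $c$ commutes with $X$, Proposition \ref{conc} gives a fixed compact
set $K'$ with
\[
 \Prob\bigl(S_{N+2}\cdot(-(N+2)X)\in K'\bigr)
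 \ge N^{-\frac d2+\frac k2-20(p+1)-o(1)}.
\]
For $k>40(p+1)$ this exceeds $N^{-d/2}$ by a positive power of $N$.
\end{proof}

\end{document}
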